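\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\Os}{O^*}
\newcommand{\ATSP}{\textsc{ATSP}}
\newcommand{\heading}[1]{\medskip\noindent\textbf{#1.}\ }

\title{Subexponential Time and Polynomial Space for the\\ Asymmetric Travelling Salesman Problem in Sparse Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Following the refutation of the Exponential Time Hypothesis, \textsc{Directed Hamiltonicity} is known to be solvable in time $2^{o(n)}$ and polynomial space. These algorithms do not handle edge weights of unrestricted size. For the \textsc{Asymmetric Travelling Salesman Problem} (\ATSP) in polynomial space, the published bounds are $\Os(4^n)$ in general and $\Os(2^{0.441(d-1)n})$ for digraphs of average outdegree $d$.

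We give a Monte Carlo algorithm for \ATSP{} with arbitrary integer weights that runs in time $\Os(2^{O(dn/\log^{1/13}n)})$ and polynomial space. This is subexponential for every fixed $d$.

The result follows from a general theorem: any linear function can be minimized over the solutions of a sparse system of Boolean constraints in subexponential time and polynomial space. The proof uses random elements of a sumset as certificates of low weight. It also gives subexponential polynomial space algorithms for some dense problems, including maximum weight independent set and vehicle routing with routes of bounded size.
\end{abstract}

\section{Introduction}

Given a digraph on $n$ vertices, \textsc{Directed Hamiltonicity} asks for a cycle through all of them. In \ATSP{} the edges carry integer weights written in binary, and the cycle should be as light as possible. We use $\Os$ to hide factors polynomial in the input length. Logarithms are binary.

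Bellman~\cite{Bellman} and Held and Karp~\cite{HK} solve \ATSP{} in time and space $\Os(2^n)$. In polynomial space the record is $\Os(4^n)$, by the method of Gurevich and Shelah~\cite{GS} (see also \cite[Appendix A]{ANW}). Recent time--space tradeoffs~\cite{ANW,DK} leave both endpoints unchanged. Kowalik and Majewski~\cite{KM} studied how much sparsity helps. For average outdegree $d$ they obtained time $\Os(2^{0.441(d-1)n})$ in polynomial space and $\Os(d^{n/2})$ in exponential space.

\paragraph{Unweighted problems.}
The picture without weights changed in 2026. Koana and Kumabe~\cite{KK} solved \textsc{Directed Hamiltonicity} in time $O(1.9133^n)$. Preprints of OpenAI~\cite{OpenAI} and Anthropic~\cite{Anthropic} then refuted the Exponential Time Hypothesis. Building on them, Koana, Kumabe and Nederlof~\cite{KKN} and Ajaykrishnan, Lokshtanov, Saurabh and Xue~\cite{ALSX} solved \textsc{Directed Hamiltonicity} in subexponential time. Table~\ref{tab} summarizes the situation.

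\begin{table}[ht]
\centering
\begin{tabular}{lllll}
\toprule
Problem & Digraphs & Time & Space & Source\\
\midrule
Hamiltonicity & general & $2^{O(n(\log\log n)^2/\sqrt{\log n})}$ & polynomial & \cite{KKN}\\
\midrule
\ATSP & general & $2^n$ & exponential & \cite{Bellman,HK}\\
 & & $4^n$ & polynomial & \cite{GS,ANW}\\
\midrule
\ATSP & average & $d^{n/2}$ & exponential & \cite{KM}\\
 & outdegree $\le d$ & $2^{0.441(d-1)n}$ & polynomial & \cite{KM}\\
 & & $2^{O(dn/\log^{1/13}n)}$ & polynomial & Theorem~\ref{thm:atsp}\\
\bottomrule
\end{tabular}
\caption{Running times, with polynomial factors omitted. The last algorithm is Monte Carlo.}
\label{tab}
\end{table}

\paragraph{Why weights are an obstacle.}
Small weights can be added up by a few extra constraints, and weights with small doubling can be handled as well~\cite{Stoian}. In general, however, the weight of a tour has far more than $n$ bits. Scaling does not help directly. Each scale leaves behind a constraint that involves all the edges, and there are polynomially many scales. We know of no published subexponential algorithm for \ATSP, even for outdegree two and with exponential space.

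\paragraph{Main results.}
Our first result replaces the constant $0.441$ above by a quantity that tends to zero.

\begin{theorem}\label{thm:atsp}
There is a Monte Carlo algorithm that solves \ATSP{} in digraphs of average outdegree at most $d$ in time $\Os(2^{O(dn/\log^{1/13}n)})$ and polynomial space. The same holds in arbitrary digraphs if $d\ge1$ bounds the average number of distinct weights on the edges leaving a vertex.
\end{theorem}

Undirected graphs are covered too, by replacing each edge with two opposite ones. All our algorithms output only feasible solutions, and they output an optimal one with probability at least $1/2$.

Theorem~\ref{thm:atsp} follows from a statement that is not specific to tours. It concerns the constraint systems whose satisfiability is decided in~\cite{OpenAI,Anthropic}. They are defined in Section~\ref{sec:systems}.

\begin{theorem}\label{thm:general}
Given a constraint system of size $N$ that describes a set $S\subseteq\{0,1\}^m$, and a vector $w\in\mathbb Z^m$, a Monte Carlo algorithm finds $x\in S$ minimizing $\sum_jw_jx_j$ in time
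\[
\Os\bigl(2^{O(N\log\log N/\log^{1/12}N)}\bigr)
\]
and polynomial space.
\end{theorem}

Combined with known sparsification lemmas, this also applies to dense instances.

\begin{theorem}\label{thm:dense}
For every fixed $q$ there is $c>0$ such that the following problems, with arbitrary integer weights, have Monte Carlo algorithms running in time $\Os(2^{O(n/\log^cn)})$ and polynomial space.
\begin{enumerate}
\item[(a)] Finding a lightest satisfying assignment of a $q$-CNF formula on $n$ variables. This includes maximum weight independent set.
\item[(b)] Finding a lightest partition of an $n$-element set into members of a given family of sets of size at most $q$. This includes capacitated vehicle routing with $n$ customers, an unlimited fleet and at most $q$ customers per route.
\end{enumerate}
\end{theorem}

\paragraph{The idea.}
Suppose we know a light vector $z$ that is a sum of $K$ solutions. If $z$ is written as a sum of $K$ solutions in any other way, then every summand is light, because none of the others can beat the optimum. So ``$x$ occurs in a decomposition of $z$'' certifies that $x$ is light. This condition is sparse, and it does not mention the weights.

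A counting argument shows that the optimum occurs in a decomposition of many light sums, however atypical it is. We therefore draw random sums, keep the lightest one, and restrict the search to the solutions it certifies. We measure progress by the number of sums that remain, rather than by the precision of the weights. As a result, $O(\log^{1/12}N)$ rounds suffice and each round stores a single sum. This is what keeps the space polynomial.

The counting argument adapts a proof of Gyarmati, Matolcsi and Ruzsa~\cite{GMR}. We sample by hashing, as in~\cite{VV,JVV}, and we encode before hashing, as in~\cite{IKOS}. Our description of tours by constraints follows~\cite{KKN}.

\paragraph{What remains open?}
We do not obtain subexponential time and polynomial space for \ATSP{} in all digraphs. The known polynomial space sparsification leaves outdegree $O(\log^4n)$, while Theorem~\ref{thm:atsp} needs $d=o(\log^{1/13}n)$ to be subexponential. Our algorithms are also randomized, and they are of asymptotic interest only.

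\section{Reductions to constraint systems}

In this section we state the known results that we use and derive Theorem~\ref{thm:atsp} from Theorem~\ref{thm:general}.

\subsection{Constraint systems}\label{sec:systems}

A \emph{constraint system} has Boolean variables and constraints. A constraint consists of a set of variables, called its \emph{scope}, and a predicate on them. The system has \emph{size} $N$ if
\begin{itemize}
\item it has at most $N$ variables, and the sizes of the scopes sum to at most $N$;
\item every scope has at most $N^{9/10}$ variables;
\item every predicate is given by a program that runs in time $N^{O(1)}$.
\end{itemize}
A system of size $N$ also has size $N'$ for every $N'\ge N$. If $m$ of its variables are distinguished, the system \emph{describes} the set of restrictions of its satisfying assignments to those variables.

\begin{theorem}[\cite{OpenAI,Anthropic}, as stated in {\cite[Theorem 2.2]{KKN}}]\label{thm:csp}
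Satisfiability of a constraint system of size $N$ can be decided deterministically in time $2^{O(N/\sqrt{\log N})}$ and space $N^{O(1)}$.
\end{theorem}

Within the same bounds we can find a satisfying assignment, by fixing the variables one at a time. We can also test whether the described set has exactly one element: find an element, and then try the opposite value for each distinguished variable in turn.

\subsection{Known reductions}

The first reduction bounds the length of the weights.

\begin{theorem}[Frank and Tardos~\cite{FT}]\label{thm:ft}
Given $w\in\mathbb Z^m$, one can compute in polynomial time a vector $\bar w\in\mathbb Z^m$ with entries of $O(m^3)$ bits such that $w\cdot b$ and $\bar w\cdot b$ have the same sign for all $b\in\{-1,0,1\}^m$.
\end{theorem}

The second bounds the maximum outdegree. It is the case $r=\lceil n/\log^2n\rceil$ of \cite[Theorem~1.2]{ALSX}.

\begin{theorem}[\cite{ALSX}]\label{thm:sparsify}
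Given an instance of \ATSP, one can list $2^{O(n/\log n)}$ spanning subgraphs of maximum outdegree $O(\log^4n)$ in time $\Os(2^{O(n/\log n)})$ and polynomial space. If the input has a Hamiltonian cycle, then one of these subgraphs contains a Hamiltonian cycle of minimum weight.
\end{theorem}

\subsection{Describing Hamiltonian cycles}

For a weighted digraph $H$, let $I(H)$ be the set of pairs $(v,\omega)$ such that some edge of weight $\omega$ leaves $v$. For a Hamiltonian cycle $C$, define $x^C\in\{0,1\}^{I(H)}$ by letting $x^C_{v,\omega}=1$ exactly when $C$ leaves $v$ by an edge of weight $\omega$. The weight of $C$ is then $\sum\omega\,x^C_{v,\omega}$.

The next lemma uses the hierarchy of triples and the block encoding of~\cite{KKN}. We include a proof because we need access to the vector $x^C$.

\begin{lemma}\label{lem:describe}
Let $H$ have $n=2^h$ vertices and maximum outdegree at most $D=O(\log^4n)$. In time $\Os(2^{O(\sqrt n\log^2n)})$ and polynomial space one can list constraint systems of size $O(|I(H)|+n(\log\log n)^2)$ such that the union of the sets they describe is $\{x^C: C\text{ is a Hamiltonian cycle of }H\}$. A corresponding cycle $C$ can be read off from any satisfying assignment.
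\end{lemma}

\begin{proof}
We may assume that $n$ is large. For $1\le\ell\le h$, let $U_\ell$ be the set of triples $(a,b,c)$ such that $H$ has walks of length exactly $2^{\ell-1}$ from $a$ to $b$ and from $b$ to $c$. For $\ell=h$ we also require $a=c$. These sets are computable in polynomial time, and $|U_\ell|\le n\cdot\min(D^{2^\ell},n^2)$.

The \emph{halves} of $(a,b,c)$ are $(a,b)$ and $(b,c)$, and its \emph{span} is $(a,c)$. A \emph{hierarchy} is a sequence of sets $T_\ell\subseteq U_\ell$ with $|T_\ell|=n/2^\ell$ such that
\begin{enumerate}
\item[(i)] for $\ell\ge2$, the halves of $T_\ell$ and the spans of $T_{\ell-1}$ form the same multiset;
\item[(ii)] every vertex is the first entry of exactly one half of $T_1$.
\end{enumerate}

A Hamiltonian cycle $v_0,\dots,v_n=v_0$ gives the hierarchy
\[
T_\ell=\bigl\{(v_{i2^\ell},\,v_{i2^\ell+2^{\ell-1}},\,v_{(i+1)2^\ell}):0\le i<n/2^\ell\bigr\}.
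\]
Conversely, take any hierarchy. We claim that the halves of each $T_\ell$ are the consecutive pairs of a cyclic sequence of vertices. This is clear for $\ell=h$. By (i), inserting the middle entries of $T_{\ell-1}$ carries the claim from $\ell$ to $\ell-1$. The halves of $T_1$ are edges, so they form a closed walk. By (ii), this walk is a Hamiltonian cycle.

\heading{Encoding}
Split the vertices into $B=\lceil n^{1/4}\rceil$ blocks $V_1,\dots,V_B$ of size $O(n^{3/4})$. Let $U_{\ell,p,p'}$ consist of the triples of $U_\ell$ with first entry in $V_p$ and middle entry in $V_{p'}$. We enumerate all tables of integers $0\le r_{\ell,p,p'}\le|U_{\ell,p,p'}|$ satisfying
\[
\sum_{p,p'}r_{\ell,p,p'}=n/2^\ell,\qquad \sum_{p'}r_{\ell,p,p'}\le|V_p|,\qquad\sum_pr_{\ell,p,p'}\le|V_{p'}|.
\]
There are at most $(n+1)^{hB^2}=2^{O(\sqrt n\log^2n)}$ tables. For the hierarchy of a Hamiltonian cycle, the numbers $|T_\ell\cap U_{\ell,p,p'}|$ form one of them.

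Fix a table. For each $(\ell,p,p')$ we create a group of $\bigl\lceil\log\binom{|U_{\ell,p,p'}|}{r_{\ell,p,p'}}\bigr\rceil$ variables, which encodes $T_\ell\cap U_{\ell,p,p'}$ by its lexicographic index. We also create the distinguished variables $x_{v,\omega}$.

There is one constraint for each pair $(\ell,p)$. It rejects invalid indices. For $\ell\ge2$ it checks (i) for the pairs whose first entry lies in $V_p$. For $\ell=1$ it checks (ii) for the vertices of $V_p$, and checks that their variables $x_{v,\omega}$ record the weights of the chosen edges. Constraints with an empty scope are evaluated at once.

\heading{Size}
Constraint $(\ell,p)$ reads only the groups $(\ell,p,\cdot)$, $(\ell,\cdot,p)$ and $(\ell-1,p,\cdot)$, and at most $D|V_p|$ distinguished variables. These at most $3B$ groups encode at most $3|V_p|$ triples. Hence the scope has $O(n^{3/4}\log^4n)\le n^{9/10}$ variables.

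Each variable lies in at most three scopes. The groups of level $\ell$ have at most
\[
B^2+\log\binom{|U_\ell|}{n/2^\ell}\le B^2+\frac n{2^\ell}\bigl(\ell+2+\min(2^\ell\log D,\,2\log n)\bigr)
\]
variables in total. Each level $\ell\le\log\log n$ contributes $O(n\log D)$, and the remaining levels contribute $O(n)$ together. The sum is $O(n(\log\log n)^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:atsp}]
In both cases of the theorem, the input $G$ satisfies $|I(G)|\le dn$. We replace one vertex by a directed path of zero-weight edges so that $n$ becomes a power of two. Incoming edges enter the first vertex of this path, and outgoing edges leave the last. This changes $n$ and $|I(G)|$ by $O(n)$.

We go through the subgraphs $H$ of Theorem~\ref{thm:sparsify} and, for each of them, through the systems of Lemma~\ref{lem:describe}. To each satisfiable system we apply Theorem~\ref{thm:general}, giving $x_{v,\omega}$ the weight $\omega$. We extend the result to a satisfying assignment and read off a cycle. Only the lightest cycle seen so far is stored.

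If $G$ is Hamiltonian, then one of the systems describes a set containing $x^C$ for an optimal $C$. That call returns an optimal cycle with probability at least $1/2$. There are $2^{O(n/\log n)}$ calls, each with $N=O(dn+n(\log\log n)^2)$. The exponent of the running time is therefore
\[
O\bigl(dn(\log\log n)^3/\log^{1/12}n\bigr)=O\bigl(dn/\log^{1/13}n\bigr).\qedhere
\]
\end{proof}

\section{Polynomial space algorithm}

We now prove Theorem~\ref{thm:general}. We first prove the counting lemma, then give two subroutines, and finally combine them.

\subsection{Preliminaries}

Fix a system of size $N$ describing $S\subseteq\{0,1\}^m$. We may assume that $S\neq\emptyset$, that $m\ge1$, and that $N$ is large. Put
\[
k=\lceil\log^{1/12}N\rceil,\qquad K=k^2,\qquad M=N\lceil\log(K+1)\rceil,\qquad Q=2^{\lceil M/k\rceil}.
\]
The running time claimed in the theorem is $\Os(2^{O(M/k)})$.

\heading{Weights}
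For an integer vector $z$, write $w(z)=\sum_jw_jz_j$. We apply Theorem~\ref{thm:ft} and then replace each $w_j$ by $(K+1)^mw_j+(K+1)^{j-1}$. The weights now have $N^{O(1)}$ bits, and $w$ is injective on $\{0,\dots,K\}^m$. Let $x^*$ be the unique minimizer of $w$ over $S$. It is also a minimizer for the original weights.

\heading{Sumsets}
For $R\subseteq S$, let $jR$ be the set of all sums of $j$ elements of $R$, with repetitions allowed. Note that $|KR|\le(K+1)^m\le2^M$.

We use the Loomis--Whitney inequality~\cite{LW}. If $\mathcal T$ is a finite set of $K$-tuples and $\pi_i$ deletes the $i$-th entry, then $|\mathcal T|^{K-1}\le\prod_{i=1}^K|\pi_i(\mathcal T)|$.

\begin{lemma}\label{lem:count}
Let $x^*\in R\subseteq S$ and let $\theta$ be a number. Define
\[
L=\{z\in KR:w(z)\le\theta\},\qquad L^*=\{z\in L:z-x^*\in(K-1)R\}.
\]
Then $|L^*|\ge|L|^{1-1/K}$. In particular, $|L^*|\ge2^{-M/K}|L|$.
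\end{lemma}

\begin{proof}
Order $R$ arbitrarily. For each $z\in L$, choose the lexicographically least tuple in $R^K$ with sum $z$. Let $\mathcal T$ be the set of chosen tuples, so that $|\mathcal T|=|L|$.

Fix $i$. Distinct members of $\pi_i(\mathcal T)$ have distinct sums. Indeed, suppose that $t,t'\in\mathcal T$, that $\pi_i(t)$ and $\pi_i(t')$ have the same sum, and that $\pi_i(t')$ is lexicographically smaller. Replace the entries of $t$ outside position $i$ by those of $t'$. This gives a smaller tuple with the same sum as $t$, which contradicts the choice of $t$.

Now map each member of $\pi_i(\mathcal T)$ to its sum plus $x^*$. We have just seen that this map is injective. Its values lie in $L^*$, since replacing an entry of a tuple by $x^*$ does not increase the weight. Hence $|\pi_i(\mathcal T)|\le|L^*|$ for every $i$, and the Loomis--Whitney inequality gives $|L|^{K-1}\le|L^*|^K$.
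\end{proof}

\subsection{Filtering subroutine}

The first subroutine turns a sum into constraints. The \emph{excess} of $z\in KS$ is the nonnegative integer $E=w(z)-Kw(x^*)$. The \emph{scale} of $z$ is $0$ if $E=0$, and otherwise it is the power of two $\Delta$ with $\Delta\le E<2\Delta$. Since $E\le2K\sum_j|w_j|$, the scale lies in a known set of $N^{O(1)}$ values.

\begin{lemma}\label{lem:filter}
Given $z\in KS$ and a candidate scale $\Delta$, one can construct in polynomial time a system of size $O(KN)$ that describes a set $F(z,\Delta)\subseteq S$. If $z-x^*\in(K-1)S$ and $\Delta$ is the scale of $z$, then
\[
x^*\in F(z,\Delta)\qquad\text{and}\qquad Kw(x)\le w(z)\ \text{ for all }x\in F(z,\Delta).
\]
\end{lemma}

\begin{proof}
Let $X=\{x\in S:z-x\in(K-1)S\}$. To describe $X$, take $K$ disjoint copies of the input system. For each $j\le m$, add a constraint saying that the $j$-th distinguished variables of the copies sum to $z_j$. Keep the distinguished variables of the first copy only.

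Each of the other $K-1$ summands weighs at least $w(x^*)$. Hence every $x\in X$ satisfies
\begin{equation}\label{eq:window}
w(x^*)\le w(x)\le w(x^*)+E.
\end{equation}
For $\Delta=0$ we put $F(z,0)=X$. If $E=0$, the claim follows from~\eqref{eq:window}.

For $\Delta>0$, define
\[
u=\frac\Delta{Km},\qquad g(x)=\sum_j\Bigl\lceil\frac{w_j}u\Bigr\rceil x_j-\Bigl\lfloor\frac{w(z)}{Ku}\Bigr\rfloor,\qquad P=4Km.
\]
Let $F(z,\Delta)$ consist of those $x\in X$ for which $(-g(x))\bmod P<2m$.

To impose this condition, split the coordinates into $\lceil\sqrt m\,\rceil$ groups of at most $\lceil\sqrt m\,\rceil$ coordinates. For each group, add $\lceil\log P\rceil$ variables and a constraint forcing them to hold the group's contribution to $g(x)$ modulo $P$. One further constraint reads these residues and performs the test. All scopes are below $N^{9/10}$, and the whole system has size $O(KN)$.

Suppose now that $\Delta\le E<2\Delta$. Since $w(z)/K=w(x^*)+E/K$, inequality~\eqref{eq:window} shows that every $x\in X$ satisfies
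\[
-2m<-\frac E{Ku}\le g(x)\le\frac Eu+m+1<3Km.
\]
In this range, the modular test is passed exactly when $g(x)\le0$.

If $g(x)\le0$, then $w(x)\le u\sum_j\lceil w_j/u\rceil x_j\le w(z)/K$, as required. Finally, $x^*\in X$ by assumption. Because $um=\Delta/K\le E/K$, we have
\[
\sum_j\Bigl\lceil\frac{w_j}u\Bigr\rceil x^*_j\le\frac{w(x^*)+um}u\le\frac{w(z)}{Ku}.
\]
The left side is an integer, so $g(x^*)\le0$.
\end{proof}

\subsection{Sampling subroutine}

Lemma~\ref{lem:count} counts distinct sums. We therefore need to sample almost uniformly from $KR$ as a set, regardless of how many decompositions each sum has. Put $b=\lceil\sqrt N\rceil$.

\begin{lemma}\label{lem:sample}
There is a randomized procedure $\mathsf{Sample}(R,\lambda)$ with the following properties. Its input is a system of size $O(kKN)$ describing $R\subseteq S$, and an integer $1\le\lambda\le M$. It runs in time $2^{O(N/k)}$ and polynomial space, and it outputs an element of $KR$ or nothing. If $2^{\lambda(k-1)b}\ge2|KR|$, then each element of $KR$ is output with probability between $2^{-\lambda kb-1}$ and $2^{-\lambda kb}$.
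\end{lemma}

\begin{proof}
Let $s=\lceil\log(kb)\rceil$. A vector $z\in\{0,\dots,K\}^m$ takes at most $M$ bits in binary. Pad these bits with zeros and arrange them as a matrix over $\mathbb F_{2^s}$ with $a=\lceil M/(bs)\rceil$ rows and $b$ columns.

Encode every row with a Reed--Solomon code of dimension $b$ and length $kb$. The encoded matrices of two distinct vectors differ in some row, and so they differ in more than $(k-1)b$ columns.

For each of the $kb$ columns, choose independently a uniformly random affine map $\mathbb F_2^{as}\to\mathbb F_2^\lambda$. Say that $z$ \emph{survives} if every column of its encoded matrix is mapped to zero. The values of a random affine map at two distinct points are independent and uniform. Hence, for $z'\neq z$,
\[
\Pr[z\text{ survives}]=2^{-\lambda kb},\qquad\Pr[z'\text{ survives}\mid z\text{ survives}]\le2^{-\lambda(k-1)b}.
\]
The procedure outputs $z$ if it is the only surviving element of $KR$. The stated probabilities follow from a union bound over $z'$.

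It remains to describe the surviving elements of $KR$ by a system. We use
\begin{itemize}
\item $K$ disjoint copies of the system for $R$;
\item distinguished variables for the bits of $z$, with one constraint per coordinate saying that $z_j$ is the sum over the copies;
\item variables for the encoded matrix, with one constraint per row for the encoding and one per column for the affine map.
\end{itemize}
A row constraint reads at most $(k+1)bs$ variables, and a column constraint reads $as$ variables. Both numbers are below $N^{9/10}$.

The system has size $O(kK^2N+kM)=O(k^5N)$. By Theorem~\ref{thm:csp} and the remarks after it, we can test for a unique survivor and find it in time $2^{O(k^5N/\sqrt{\log N})}$. This is $2^{O(N/k)}$, because $k^6=\Theta(\sqrt{\log N})$.
\end{proof}

\subsection{General algorithm}

One \emph{run} of the algorithm is given in Pseudocode~1. In step~4, the intersection is described by joining the two systems and identifying their distinguished variables. There are only $k$ rounds, so the system for $R$ always has size $O(kKN)$, as Lemma~\ref{lem:sample} requires.

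\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Pseudocode 1: one run.}

Start with $R\leftarrow S$ and perform the following round $k$ times.
\begin{enumerate}
\item Choose uniformly at random integers $1\le\lambda\le M$ and $0\le\tau\le4M/k$, and a candidate scale $\Delta$.
\item Call $\mathsf{Sample}(R,\lambda)$ independently $2^\tau$ times, storing only the lightest output $z$.
\item If no call produced an output, stop and return nothing.
\item Set $R\leftarrow R\cap F(z,\Delta)$.
\end{enumerate}
After the last round, return an element of $R$, or nothing if $R$ is empty.
}}
\medskip

Consider a round that starts with $x^*\in R$, and let $R'$ be the set it produces. Call the round \emph{successful} if it reaches step~4, $x^*\in R'$, and $|KR'|\le\lceil|KR|/Q\rceil$.

\begin{claim}\label{claim:round}
A round that starts with $x^*\in R$ is successful with probability at least $2^{-M/K}N^{-O(1)}$.
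\end{claim}

\begin{proof}
Let $L$ consist of the $\lceil|KR|/Q\rceil$ lightest elements of $KR$. Since $w$ is injective on $KR$, the set $L$ has the form required by Lemma~\ref{lem:count}. Let $L^*\subseteq L$ be as in that lemma.

\heading{The parameters}
Let $\lambda$ be the least integer with $2^{\lambda(k-1)b}\ge2|KR|$, and put $\ell=\lambda kb$. Then $1\le\lambda\le M$. Since $\log|KR|\le M$,
\[
\ell\le\frac k{k-1}\bigl(\log|KR|+1\bigr)+kb\le\log|KR|+\frac{M+1}{k-1}+kb+1.
\]
We have $2^\ell\ge2|L|$, so there is an integer $\tau\ge0$ with
\[
\tfrac14<2^\tau|L|\,2^{-\ell}\le\tfrac12 .
\]
Using $|L|\ge|KR|/Q$, we get $\tau\le\log Q+\frac{M+1}{k-1}+kb\le4M/k$ for large $N$. Step~1 therefore chooses these values of $\lambda$ and $\tau$ with probability $N^{-O(1)}$. We assume that it does.

\heading{The lightest sample}
By Lemma~\ref{lem:sample}, one call outputs an element of $L$ with probability at most $|L|2^{-\ell}$. It outputs an element of $L^*$ with probability at least $|L^*|2^{-\ell-1}$.

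Consider the event that exactly one call outputs an element of $L$, and that this element lies in $L^*$. By Lemma~\ref{lem:count}, its probability is at least
\[
2^\tau\cdot|L^*|2^{-\ell-1}\cdot\bigl(1-2^\tau|L|2^{-\ell}\bigr)\ge\frac{|L^*|}{16|L|}\ge\frac{2^{-M/K}}{16}.
\]
Every element of $L$ is lighter than every element of $KR\setminus L$. So on this event, step~2 stores a vector $z\in L^*$.

\heading{The filter}
The choice of $\Delta$ is independent of $z$, so it equals the scale of $z$ with probability $N^{-O(1)}$. Then Lemma~\ref{lem:filter} applies, because $z-x^*\in(K-1)R\subseteq(K-1)S$. It gives $x^*\in R'$, and $w(x)\le w(z)/K$ for every $x\in R'$.

Consequently, every element of $KR'$ lies in $KR$ and weighs at most $w(z)$. Since $z\in L$, we conclude that $KR'\subseteq L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Initially $|KR|\le2^M\le Q^k$. If all $k$ rounds are successful, then at the end $x^*\in R$ and $|KR|=1$. Thus $R=\{x^*\}$, and the run returns $x^*$. By Claim~\ref{claim:round}, this happens with probability at least
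\[
2^{-kM/K}N^{-O(k)}=2^{-O(M/k)}.
\]

Every run returns an element of $S$ or nothing, since $R\subseteq S$ throughout. We perform $2^{O(M/k)}$ independent runs and keep the lightest result. It is $x^*$ with probability at least $1/2$.

A run makes at most $k2^{4M/k}$ calls to $\mathsf{Sample}$, each taking time $2^{O(N/k)}$. The total time is therefore $\Os(2^{O(M/k)})$. At any moment we store the current system, two sums, the best solution so far, some counters, and the workspace of Theorem~\ref{thm:csp}. All of these have polynomial size.
\end{proof}

The proof uses Theorem~\ref{thm:csp} only as a black box, so faster algorithms for constraint systems would carry over. In particular, a polynomial space algorithm with exponent $O(N/\log^CN)$ for some $C>24$ would allow $k=\lceil\log^{C/6}N\rceil$. By Theorem~\ref{thm:sparsify}, this would give subexponential time and polynomial space for \ATSP{} in all digraphs.

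\section{Dense problems}

In this section we prove Theorem~\ref{thm:dense}. Both parts sparsify the input in polynomial space and then apply Theorem~\ref{thm:general}.

\begin{proof}[Proof of part (a)]
We use the sparsification lemma~\cite{IPZ} with the bounds of~\cite{CIP}. It writes a $q$-CNF formula as a disjunction of at most $2^{\varepsilon n}$ such formulas on the same variables, each with $(q/\varepsilon)^{O(q)}n$ clauses. They can be listed in time $2^{\varepsilon n}n^{O(q)}$ and polynomial space.

Take $\varepsilon=\log^{-c}n$, where $c=c(q)\le1/26$ is so small that each formula is a system of size $O(n\log^{1/26}n)$. Applying Theorem~\ref{thm:general} to each of them takes total time $\Os(2^{O(\varepsilon n)})$.
\end{proof}

For part (b) we follow the treatment of unweighted set cover in~\cite{KKN} and use their container lemma.

\begin{lemma}[{\cite[Lemma 3.1]{KKN}}]\label{lem:container}
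Let $\mathcal D\subseteq2^U$ be closed under taking subsets, and suppose that it has fewer than $D^\ell$ members of size at most $\ell$. Suppose that membership of such sets can be tested in time $t$ and space $\sigma$. Then one can list fewer than $D^\ell$ subsets of $U$, each of size less than $2\ell D$, such that every member of $\mathcal D$ is contained in one of them. This takes time $tD^{2\ell}|U|^{O(1)}$ and space $\sigma+|U|^{O(1)}$.
\end{lemma}

\begin{proof}[Proof of part (b)]
Let $U=\{A_1,A_2,\dots\}$ be the given family of nonempty sets. Replace the weight $w(A_i)$ by $2^{|U|}w(A_i)+2^{i-1}$. Distinct subfamilies now have distinct weights, and a lightest partition is also lightest for the original weights.

Let $\mathcal D$ consist of the subfamilies that form the lightest partition of their union. It contains the optimal solution, if there is one. It is closed under taking subsets, because a lighter partition of the union of some of the parts could be substituted for them.

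Put $\varepsilon=\log^{-1/(13q)}n$, $\ell=\lceil\varepsilon n/q\rceil$ and $D=(3n/(q\ell))^q\le(3/\varepsilon)^q$. A member of $\mathcal D$ is determined by its union. So at most $(en/(q\ell))^{q\ell}<D^\ell$ members have size at most $\ell$.

To test membership, we compute the lightest partition of a set of $s\le q\ell$ elements. For $s\le3q$ we use exhaustive search. For larger $s$, the parts of any partition can be divided into two groups, each covering at most $2s/3$ elements. We try all such divisions of the elements and recurse. This takes time $\Os(2^{O(s)})$ and polynomial space.

Lemma~\ref{lem:container} now lists families of $O(n\varepsilon^{1-q})$ sets in time $\Os(2^{O(\varepsilon\log(1/\varepsilon)n)})$. One of them contains the optimal solution.

For each listed family we build a system with one distinguished variable per set, requiring every element to be covered exactly once. To keep the scopes small, split the sets containing a given element into groups of at most $\sqrt n$. Add a Boolean variable equal to the sum in each group, and require exactly one of these variables to be $1$.

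The system has size $O(n\varepsilon^{1-q})$. Theorem~\ref{thm:general} solves it with exponent $O(n\varepsilon^{1-q}/\log^{1/13}n)=O(\varepsilon n)$. The claimed bound follows with $c=1/(14q)$.

For vehicle routing, let $U$ consist of the sets of at most $q$ customers that respect the capacity. The weight of a set is the length of a shortest route from the depot that serves it.
\end{proof}

\end{document}
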